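\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bO}{\mathbf O}
\newcommand{\bD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fW}{{}^fW}
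\newcommand{\uw}{{\underline w}}
\newcommand{\uy}{{\underline y}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Refl}{Ref}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Pic}{Pic}

\title{Affine Springer fibers and effectivity of Breuil--M\'ezard cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the generic Breuil--M\'ezard cycles of Feng and Le Hung are effective, for unramified groups of every type. To do so, we construct exact functors from modular representations of a semisimple group to Cohen--Macaulay sheaves on deformed affine Springer fibers of the dual group. The construction rests on a vanishing theorem for the affine Steinberg scheme. It uses neither patching nor Lusztig's character formula.
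\end{abstract}

\section{Introduction}
This paper concerns the positivity of Breuil--M\'ezard cycles. The geometric Breuil--M\'ezard conjecture attaches to each Serre weight $\sigma$ a cycle $\cZ(\sigma)$ on the Emerton--Gee stack, and writes the special fibers of potentially crystalline stacks as sums of these cycles. The cycles are expected to be effective (see \cite{EG} and \cite[Section 8.1]{LLHLM}). This is the part of the conjecture that excludes cancellation in the sums, so that the supports of the $\cZ(\sigma)$ determine the supports of the special fibers.

For generic weights, Feng and Le Hung \cite{FLH} constructed the cycles and proved the identities for unramified groups of every type. Their theorem gives cycles with rational coefficients, and makes no assertion about signs.

\medskip
\noindent\textbf{Main result.}
We show that these coefficients are nonnegative integers. The cycles of \cite{FLH} are transferred from a deformed affine Springer fiber. On that fiber we realize them as support cycles of Cohen--Macaulay sheaves, which are the values of an exact functor on simple modules.

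\medskip
\noindent\textbf{Earlier work.}
Effective cycles have been constructed for $GL_2$ \cite{CEGS} and $GL_3$ \cite[Theorem 7.5]{BLL}, and, under an inexplicit genericity condition, for $GL_n$ \cite{LLHLM} and $GSp_4$ \cite{Lee}. These results use Taylor--Wiles patching, which restricts the group. We know of no earlier effectivity theorem that covers the generic Serre weights of an arbitrary type.

The construction in \cite{FLH} uses the Grothendieck group version of \cite{BBMY}, which relates the small quantum group to microlocal sheaves on a complex affine Springer fiber. Positivity of characteristic cycles in that setting does not imply our result, for two reasons. First, simple characters in characteristic $p$ can differ from the quantum ones for very large $p$ \cite{Wi}. Second, to reach the deformed fiber one has to \emph{invert} a specialization map, and this need not preserve effectivity. We work in characteristic $p$ and on the deformed fiber itself.

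\subsection{Notation}
Let $k=\overline{\mathbb F}_p$, and let $\bO$ be its ring of Witt vectors. Let $G$ be a simply connected semisimple group over $k$ with Coxeter number $h<p$. Let $H$ be the split simply connected group over $\bO$ whose roots are the coroots of $G$. Fix a maximal torus and a Borel subgroup $T\subset B\subset H$, with Lie algebras $\mathfrak t\subset\mathfrak b\subset\mathfrak h$. Put $\cB=H/B$, and let $d$ be its relative dimension.

Let $I$ be the Iwahori subgroup defined by $B$, and $\Fl=H((t))/I$ the affine flag variety over $\bO$ (see \cite{Fa}). We write $(W,S)$ for the affine Weyl group and $(W_f,S_f)$ for the finite one, with longest element $w_0$. Let $\fW$ be the set of minimal representatives of $W_f\backslash W$. A \emph{root} means a real affine root $\alpha+j\delta$ of $H$. For $y\in W$, set
\[
\Fl_y=IyI/I,\qquad \Inv(y)=\{\beta>0\mid y^{-1}\beta<0\}.
\]

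For $w\in\fW$, let $L(w)$, $\Delta(w)$, $\nabla(w)$ and $\mathsf T(w)$ be the simple, Weyl, induced and indecomposable tilting $G$-modules of highest weight $w\cdot_p0$. Given a finite lower ideal $\Lambda\subset\fW$ for the Bruhat order, $\Rep_\Lambda$ denotes the Serre subcategory generated by the $L(w)$ with $w\in\Lambda$. It is a highest weight category, and these categories exhaust the principal block.

An operator $v=A+f\partial_t$, with $A\in\mathfrak h((t))$ and $f$ a polynomial divisible by $t$, defines a vector field on $\Fl$. Put
\[
g^{-1}v=\Ad(g^{-1})A+f\,g^{-1}\partial_tg+f\partial_t .
\]
The vector field vanishes at $gI$ exactly when $g^{-1}v\in\Lie(I)+f\partial_t$. Given a field $\kappa\supset k$ and elements $\gamma\in\mathfrak t_\kappa$, $\varepsilon\in\kappa$, the \emph{deformed affine Springer fiber} $Y_\gamma^\varepsilon\subset\Fl_\kappa$ is the zero locus of
\[
v_0=t\gamma+\varepsilon t^2\partial_t .
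\]
For $\varepsilon=0$ it is the affine Springer fiber of $t\gamma$.

The $T$-fixed points of $\Fl_\kappa$ are indexed by $W$. By the localization theorem \cite{EdG}, the equivariant class of a $T$-stable cycle $Z$ has a unique expression $\Loc(Z)=\sum_y e_y[y]$, where the $e_y$ are rational functions on $X_*(T)_{\mathbb Q}$. We write $\mathbf e$ for the product of the tangent weights of $\cB$ at its base point.

\subsection{The main theorem}
\begin{defin}
The pair $(\gamma,\varepsilon)$ is \emph{$\Lambda$-generic} if $\alpha(\gamma)+j\varepsilon\neq0$ for all $\alpha+j\delta\in\Inv(y)$ and all $y\in W_f\Lambda$.
\end{defin}

Let $Y_\Lambda$ be the intersection of $Y_\gamma^\varepsilon$ with $\bigcup_{y\in W_f\Lambda}\Fl_y$. For a coherent sheaf $\cF$ with support of dimension at most $d$, let $\cyc\cF$ be its $d$-dimensional support cycle.

\begin{thm}\label{main}
Let $(\gamma,\varepsilon)$ be $\Lambda$-generic. There is an exact functor
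\[
\Phi:\Rep_\Lambda\longrightarrow\Coh(\Fl_\kappa)
\]
that sends every nonzero module to a Cohen--Macaulay sheaf of pure dimension $d$ with support in $Y_\Lambda$. For $w\in\Lambda$, it satisfies
\begin{equation}\label{class}
\Loc\bigl(\cyc\Phi(\Delta(w))\bigr)=\frac1{\mathbf e}\sum_{u\in W_f}(-1)^{\ell(u)}[uw].
\end{equation}
\end{thm}

A $d$-cycle on $Y_\Lambda$ is determined by its localized class (Lemma~\ref{cells}). So \eqref{class} computes $\cyc\Phi(M)$ from the character of $M$, as an alternating sum. The theorem shows that this sum is effective.

\begin{exa}
For $G=SL_2$, the variety $Y_\Lambda$ is a chain of projective lines. The Weyl module of highest weight $2p-2$ gives three consecutive lines. Its trivial composition factor gives the middle line $\cB$, and its simple quotient gives the other two.
\end{exa}

\subsection{Applications}
Let $\mathbf G$ be an unramified group over $\mathbb Q_p$ satisfying the standing hypotheses of \cite{FLH}: its derived group is simply connected, its center is connected, and it has a local twisting element. Theorem 1.3.1 of \cite{FLH} provides $d$-cycles $\cZ^{\rm EG}(\sigma)$ on the reduced Emerton--Gee stack of ${}^L\mathbf G$ such that
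\begin{equation}\label{BM}
[\cX_{\mathbb F}^{\lambda+\rho,\tau}]=\sum_\sigma n_\sigma(\lambda,\tau)\,\cZ^{\rm EG}(\sigma)
\end{equation}
for every dominant $\lambda$ and every $2h_{\lambda+\rho}$-generic tame inertial parameter $\tau$. Here $h_\mu=\max_\alpha\langle\mu,\alpha^\vee\rangle$, and $n_\sigma(\lambda,\tau)$ is the multiplicity of $\sigma$ in the reduction of the locally algebraic type attached to $(\lambda,\tau)$. We call such pairs $(\lambda,\tau)$ \emph{generic}. Their existence forces $p>h$.

\begin{thm}\label{effective}
Every cycle $\cZ^{\rm EG}(\sigma)$ constructed in \cite{FLH} has nonnegative integer coefficients. Hence the Breuil--M\'ezard conjecture for generic pairs holds with effective cycles.
\end{thm}

We need no genericity beyond that of \cite{FLH}. We make no claim about nongeneric pairs. Two further results come out of the paper.
\begin{enumerate}
\item For a generic pair, the support of $[\cX_{\mathbb F}^{\lambda+\rho,\tau}]$ depends only on the set of Jordan--H\"older factors of the reduced type (Corollary~\ref{supports}).
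\item The components of the affine Steinberg scheme of Section~2 have Cohen--Macaulay normalizations (Theorem~\ref{vanishing}). This is an affine counterpart of a theorem of Bezrukavnikov and Riche \cite[Theorem 2.2.1]{BR12}.
\end{enumerate}
Only Section~5 depends on \cite{FLH}.

\subsection{Summary of the proof}
Our model is Bezrukavnikov's functor from category $\cO$ to coherent sheaves on the finite Steinberg variety. It sends Verma modules to dualizing sheaves of components, and dual Verma modules to structure sheaves. Its role in the trianguline Breuil--M\'ezard theory of \cite{BHS} is explained in \cite{EGH}.
\begin{enumerate}
\item \textbf{Step 1.} In Sections 2 and 3.2 we construct the affine analogues $\omega_w$ and $\cO_w$ of these sheaves. We place them in a family of divisorial sheaves indexed by a real weight. When the weight crosses a wall, the sheaf changes by a term attached to a shorter element of $W$. Induction and Nakayama's lemma then give the vanishing we need. Moving a real weight across walls is a technique from the theory of Hodge modules \cite{DV}. Here it is applied to coherent sheaves in mixed characteristic.
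\item \textbf{Step 2.} In Section 3.3 we lift Bott--Samelson bimodules and their morphisms to sheaves. Rouquier complexes become resolutions of $\omega_w$ and $\cO_w$.
\item \textbf{Step 3.} In Section 4 we restrict to $v_0$ and integrate over $\cB$. The result factors through tilting $G$-modules by \cite{RW,BR22}. Exactness is checked on Weyl modules and induced modules, where it follows from Step 1.
\end{enumerate}

\section{The affine Steinberg scheme}
In Section 2.1 we let the vector field vary and describe the components of its zero locus. Section 2.2 introduces the correspondences that relate adjacent components, and Section 2.3 describes the components in codimension one.

\subsection{Components and evaluation maps}
Consider the affine spaces over $\bO$
\[
V=\mathfrak b\oplus t\mathfrak h\oplus\dots\oplus t^m\mathfrak h\oplus\bO\, t\partial_t\oplus\bO\, t^2\partial_t,
\qquad
\mathfrak a=\mathfrak t\oplus\bO\, t\partial_t .
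\]
The group $W$ acts faithfully on $\mathfrak a$. The roots are linear forms on $\mathfrak a$, with $\delta$ the coefficient of $t\partial_t$. Since $p$ is odd, the positive roots are pairwise non-associate primes of $R=\bO[\mathfrak a]$. This fails over $k$, which is why we work over $\bO$.

For a scheme of finite type over $\bO$, the dimension of a point is the transcendence degree of its residue field, increased by one if the point lies in the generic fiber. Let $n=\dim V$, and let $K$ be the function field of $V$. Coherent sheaves on an ind-scheme are always supported on a closed subscheme of finite type.

Define
\[
\St=\{(v,x)\in V\times\Fl\mid v\text{ vanishes at }x\}.
\]
Taking the $\mathfrak a$-components of $v$ and of $g^{-1}v$, where $x=gI$, gives two morphisms $\ev_1,\ev_2:\St\to\mathfrak a$. We regard roots as functions on $\St$ through $\ev_1$. Put $Z_y^\circ=\St\cap(V\times\Fl_y)$, and let $Z_y$ be its closure.

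Each of our arguments involves only finitely many $y\in W$. We take $m$ so large that, for all of them, the kernel of $V\to\mathfrak a$ spans every tangent space of $\Fl_y$.

\begin{lem}\label{strata}
The scheme $Z_y^\circ$ is irreducible of dimension $n$. On it, $\ev_1$ is smooth and $\ev_2=y^{-1}\ev_1$. If a positive root $\beta$ vanishes at a point of $\St$ of dimension $n-1$, then $\ev_1$ maps this point to the generic point of $\{\beta=0\}$. In particular, no other positive root vanishes there.
\end{lem}
\begin{proof}
The vector fields in $V$ are tangent to $\Fl_y$, so $Z_y^\circ$ is the kernel of a surjection from $V\times\Fl_y$ to the tangent bundle. By the choice of $m$, the map of vector bundles $Z_y^\circ\to\mathfrak a\times\Fl_y$ is surjective. The formula for $\ev_2$ holds because $I$ does not change $\mathfrak a$-components. Finally, a point of dimension $n-1$ has codimension one in some $Z_y^\circ$, and $\ev_1$ is flat there.
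\end{proof}

\subsection{Correspondences in rank one}
Fix $s\in S$, with simple root $\alpha_s$. Let $\pi_s:\Fl\to\Fl^s$ be the corresponding $\mathbb P^1$-bundle and $\cT_s$ its relative tangent bundle. Set
\[
\cP=\{(v,x,x')\mid (v,x)\in\St,\ \pi_s(x)=\pi_s(x')\}.
\]
Let $q_1:\cP\to\St$ and $q_2:\cP\to V\times\Fl$ forget $x'$ and $x$, respectively. Then $q_1$ is a $\mathbb P^1$-bundle with section $D=\{x=x'\}$ and relative tangent bundle $\cT=q_2^*\cT_s$.

The value of $v$ at $x'$ is a section of $\cT$ that vanishes on $D$. Write it as $1_D\cdot\psi$, where $1_D$ is the canonical section of $\cO(D)$ and $\psi$ is a section of $\cT(-D)$. The bundle $\cT(-D)$ has degree one on the fibers of $q_1$ and is canonically trivial on $D$. The restriction $\psi|_D$ is the linear part of the vector field. After fixing a sign, we have
\begin{equation}\label{linear part}
\psi|_D=\alpha_s\circ\ev_2,\qquad\text{which equals } w\alpha_s\text{ over }Z_w .
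\end{equation}
Let $\Xi\subset\cP$ be the zero scheme of $1_D\psi$, and let $\Sigma\subset\Xi$ be that of $\psi$. Then $q_2$ maps $\Xi$ to $\St$.

Suppose that $ws>w$. A vector field in $V$ that vanishes at a point of $\Fl_{ws}$ also vanishes at its image in $\Fl_w$. Therefore
\begin{equation}\label{open cell}
q_2:(\Sigma\setminus D)\cap q_1^{-1}(Z_w^\circ)\xrightarrow{\ \sim\ }Z_{ws}^\circ .
\end{equation}
Where $w\alpha_s$ is invertible, the left side is a section of $q_1$, by \eqref{linear part}. Since $\Inv(ws)=\Inv(w)\sqcup\{w\alpha_s\}$, induction on length gives the following.

\begin{lem}\label{birational}
Over the open subset of $V$ where all roots in $\Inv(w)$ are invertible, $Z_w$ equals $Z_w^\circ$ and maps isomorphically to $V$.
\end{lem}

Thus $Z_w\to V$ is proper and birational, and so it is an isomorphism over every point of codimension one.

\subsection{Boundary divisors}
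Let $\Refl(w)$ be the set of reflections $r$ with $wr<w$. For $r\in\Refl(w)$, let $\beta_r\in\Inv(w)$ be the root of $wrw^{-1}$, and let $E_r\subset Z_w$ be the strict transform of $\{\beta_r=0\}\subset V$. If $ws>w$, then
\[
\Refl(ws)=\{s\}\sqcup s\Refl(w)s .
\]
Here $s$ corresponds to the root $w\alpha_s$, and $srs$ corresponds to the same root as $r$.

We recall some standard facts on line bundles \cite{Fa}. Write $\cL_\lambda$ for the line bundle of class $\lambda\in\Pic(\Fl)$, and $\langle\lambda,s\rangle$ for its degree on the fibers of $\pi_s$. These degrees identify $\Pic(\Fl)$ with $\mathbb Z^S$. The formula $s\lambda=\lambda-\langle\lambda,s\rangle[\cT_s]$ defines the usual action of $W$ on weights. For a reflection $r$, let $\langle\,\cdot\,,r\rangle$ be the pairing with its positive Kac--Moody coroot. These linear forms are pairwise non-proportional, and
\[
\langle s\lambda,s\rangle=-\langle\lambda,s\rangle,\qquad
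\langle s\lambda,r\rangle=\langle\lambda,srs\rangle\quad(r\ne s).
\]
Let $\hat\rho$ be the class all of whose degrees are $1$. Then $\langle\hat\rho,r\rangle>0$ for every $r$.

Let $\theta_{w,\lambda}$ be a trivialization of $\cL_\lambda$ on the affine space $\Fl_w$. It is unique up to $\bO^\times$. The extremal section $\theta_{w,\hat\rho}$ extends to $\overline{\Fl_w}$ and vanishes on its boundary. Comparing degrees on fibers and restricting to $D$, we obtain
\begin{equation}\label{theta}
q_2^*\cL_\lambda\cong q_1^*\cL_{s\lambda}(\langle\lambda,s\rangle D),
\qquad
\theta_{ws,\lambda}=\theta_{w,s\lambda}\cdot 1_D^{\langle\lambda,s\rangle}\quad(ws>w),
\end{equation}
where the second identity holds up to $\bO^\times$.

\begin{pro}\label{divisors}
Let $w\in W$.
\begin{enumerate}
\item Every prime divisor in $Z_w\setminus Z_w^\circ$ is one of the $E_r$. Hence $Z_w$ is regular in codimension one.
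\item If $ws>w$, then $\Sigma_w=\Sigma\cap q_1^{-1}(Z_w)$ is irreducible. Over each point of codimension one of $V$, the map $\Sigma_w\to V$ is an isomorphism, and $D$ cuts out the divisor of $w\alpha_s$.
\item The divisor of $\theta_{w,\lambda}$ on $Z_w$ is $\sum_{r\in\Refl(w)}\langle\lambda,r\rangle E_r$. In particular, no $E_r$ meets $Z_w^\circ$.
\end{enumerate}
\end{pro}
\begin{proof}
(1) The generic point $\zeta$ of such a divisor lies in $Z_y^\circ$ for some $y<w$. By Lemma~\ref{birational}, some $\beta\in\Inv(w)$ vanishes at $\zeta$. We have $w^{-1}\ev_1(\zeta)=y^{-1}\ev_1(\zeta)$. By Lemma~\ref{strata}, $wy^{-1}$ then fixes the hyperplane $\{\beta=0\}$ pointwise, so $y=s_\beta w$. It follows that $\beta\notin\Inv(y)$, and no root in $\Inv(y)$ vanishes at $\zeta$. Thus $Z_y^\circ\to V$ is a local isomorphism at $\zeta$, and $\zeta$ lies over the generic point of $\{\beta=0\}\subset V$.

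(2) Let $A\subset Z_w$ be the locus over which $\psi$ vanishes on the whole fiber. The root $w\alpha_s$ vanishes on $A$, so $A$ contains no $E_r$. Under \eqref{open cell}, the preimage of $A\cap Z_w^\circ$ is an $\mathbb A^1$-bundle contained in a divisor of $Z_{ws}^\circ$. Hence $\dim A\leq n-2$.

Now $\Sigma_w$ has pure dimension $n$. Its part over $A$ has dimension at most $n-1$, and the rest is isomorphic to $Z_w\setminus A$. Together with \eqref{linear part}, this proves (2).

(3) This follows by induction on length from (1), (2) and \eqref{theta}.
\end{proof}

\section{Cohen--Macaulay sheaves on the Steinberg scheme}
Section 3.1 sets up convolution and duality. The vanishing theorem is proved in Section 3.2 and applied to Bott--Samelson bimodules in Section 3.3.

\subsection{Convolution and duality}
Let $\bD$ be Grothendieck duality relative to $V$. It commutes with proper direct images. A coherent sheaf $\cF$ is Cohen--Macaulay of pure dimension $n$ if and only if $\bD\cF$ is a sheaf in degree zero. We call such sheaves \emph{CM}. The support of a CM sheaf on $\St$ is a union of components $Z_y$.

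For a coherent sheaf $\cF$ on $\St$ and $a\in\mathbb Z$, put
\[
\cF^a=q_1^*\cF(aD)|_\Sigma,\qquad \cF^\Xi=q_1^*\cF|_\Xi .
\]
If $\cF$ is CM, then $1_D$ and $\psi$ are nonzerodivisors on $q_1^*\cF$, by \eqref{linear part}. So $\cF^a$ and $\cF^\Xi$ are CM. The relative dualizing sheaf of $q_1$ is $\cT^{-1}$, and adjunction gives
\begin{equation}\label{duality}
\bD(\cF^a)=(\bD\cF)^{-a-1},\qquad \bD(\cF^\Xi)=(\bD\cF)^\Xi .
\end{equation}
The fibers of $q_2$ have dimension at most one, so $R^1q_{2*}$ is right exact and $R^iq_{2*}=0$ for $i>1$.

\begin{lem}\label{flop}
Let $ws>w$, and let $\cG$ be a CM sheaf on $Z_w$. Suppose that $\cF=Rq_{2*}\cG^{-a-1}$ is a CM sheaf. Then $Rq_{2*}\cF^a\cong\cG$.
\end{lem}
This is a version of the standard computation for the Atiyah flop \cite{BO}. Its proof is in Appendix A.

\subsection{The vanishing theorem}
A \emph{wall} in $\Pic(\Fl)_{\mathbb R}$ is a hyperplane $\langle\xi,r\rangle=j$, where $r$ is a reflection and $j\in\mathbb Z$. We call $\xi$ \emph{general} if it lies on no wall. For such $\xi$, define the divisorial sheaf
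\[
\cM(w,\xi)=\cO_{Z_w}\Bigl(\sum_{r\in\Refl(w)}\lfloor\langle\xi,r\rangle\rfloor E_r\Bigr).
\]
It is the subsheaf of the constant sheaf $K$ on $Z_w$ given by these pole conditions in codimension one. By Proposition~\ref{divisors}(3),
\begin{equation}\label{twist}
\cM(w,\xi-\lambda)=\theta_{w,\lambda}\cdot\bigl(\cM(w,\xi)\otimes\cL_\lambda^{-1}\bigr)
\qquad(\lambda\in\Pic(\Fl)).
\end{equation}

\begin{thm}\label{vanishing}
Let $w\in W$ and $s\in S$. Let $\xi$ be general, and put $a(\xi)=\lfloor\langle\xi,s\rangle\rfloor$.
\begin{enumerate}
\item The sheaf $\cM(w,\xi)$ is CM, and its dual is $\cM(w,-\xi)$.
\item We have $Rq_{2*}\cM(w,s\xi)^{a(\xi)}\cong\cM(ws,\xi)$.
\item Let $\xi_0$ lie on exactly one wall, belonging to some $r\in\Refl(w)$. Let $\xi_\pm$ be general and close enough to $\xi_0$, with $\langle\xi_-,r\rangle<\langle\xi_0,r\rangle<\langle\xi_+,r\rangle$. Then
\[
\cM(w,\xi_+)/\cM(w,\xi_-)\cong\cM(wr,\xi_+)/\beta_r .
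\]
\end{enumerate}
\end{thm}
\begin{proof}
We use induction on $l$. The hypothesis is that (1) and (3) hold in length at most $l$, and that (2) holds when both $w$ and $ws$ have length at most $l$. The case $l=0$ is clear.

Let $x$ have length $l+1$, and write $x=ws>w$ for any descent $s$. Put
\[
\cE(\xi)=\cM(w,s\xi)^{a(\xi)}.
\]
This is a CM sheaf of rank one on the irreducible scheme $\Sigma_w$, so it is a subsheaf of $K$. It depends only on the integers $\lfloor\langle\xi,r\rangle\rfloor$ for $r\in\Refl(x)$, and it increases with them.

\smallskip
\noindent\textbf{Step 1.} Take $\xi_0,\xi_\pm$ as in (3), for a reflection $r\in\Refl(x)$ with root $\beta$. Let $\cQ=\cE(\xi_+)/\cE(\xi_-)$ and $a=a(\xi_+)$. We show that
\begin{equation}\label{jump}
Rq_{2*}\cQ\cong\cM(xr,\xi_+)/\beta .
\end{equation}

Suppose first that $r=s$. Then $\cQ$ is the restriction of $q_1^*\cM(w,s\xi_+)(aD)$ to $\Sigma\cap D$. By \eqref{linear part}, its direct image is $(\cM(w,s\xi_+)\otimes\cT_s^{a})/\beta$, in degree zero. We have $s\xi_0+a[\cT_s]=\xi_0$, and $\xi_0$ lies on no wall belonging to $\Refl(w)$. So \eqref{twist} gives \eqref{jump}.

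Otherwise $r=sr's$ with $r'\in\Refl(w)$. Put $y=wr'$, so that $ys=xr$, and let $\cF=\cM(y,s\xi_+)$. By (3) for $w$, we have $\cQ\cong\cF^a/\beta$. Both $y$ and $ys$ have length at most $l$, so $Rq_{2*}\cF^a\cong\cM(xr,\xi_+)$ by (2).

It remains to see that $\beta$ is a nonzerodivisor on the CM sheaf $\cF^a$. A component of its support either dominates $Z_y$, or consists of whole fibers over a divisor of $Z_y$. In the second case $y\alpha_s$ vanishes on that divisor. But $y\alpha_s=s_\beta w\alpha_s\neq\pm\beta$, because $w\alpha_s\notin\pm\Inv(w)$. By Lemma~\ref{strata}, $\beta$ does not vanish on the divisor. This proves \eqref{jump}.

\smallskip
\noindent\textbf{Step 2.} We show that $\cH=R^1q_{2*}\cE(\xi)$ is zero. Move $\xi$ slightly, without changing $\cE(\xi)$, so that no point of the segment from $\xi-\hat\rho$ to $\xi$ lies on two walls. The segment crosses finitely many walls belonging to $\Refl(x)$, each in the positive direction. At each crossing $R^1q_{2*}\cQ=0$, by Step 1. Hence
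\[
R^1q_{2*}\cE(\xi-\hat\rho)\longrightarrow R^1q_{2*}\cE(\xi)
\]
is surjective. By \eqref{theta} and \eqref{twist},
\[
\cE(\xi-\hat\rho)=\theta_{x,\hat\rho}\cdot\bigl(\cE(\xi)\otimes q_2^*\cL_{\hat\rho}^{-1}\bigr).
\]
So the surjection is the map $\cH\otimes\cL_{\hat\rho}^{-1}\to\cH$ given by multiplication by $\theta_{x,\hat\rho}$. By \eqref{open cell}, $\cH$ is supported over the boundary of $\Fl_x$, where $\theta_{x,\hat\rho}$ vanishes. Nakayama's lemma gives $\cH=0$.

\smallskip
\noindent\textbf{Step 3.} Since $a(-\xi)=-a(\xi)-1$, formula \eqref{duality} gives $\bD\cE(\xi)=\cE(-\xi)$. By Step 2, applied to $\pm\xi$, the sheaf $q_{2*}\cE(\xi)$ is CM with dual $q_{2*}\cE(-\xi)$. It has rank one on $Z_x$, so as a subsheaf of $K$ it is determined by its stalks in codimension one. It agrees with $\cM(x,\xi)$ on $Z_x^\circ$ by \eqref{open cell}, and at the generic points of the $E_r$ by Proposition~\ref{divisors}(2). Hence the two sheaves are equal.

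This proves (1) for $x$ and (2) for $(w,s)$. Statement (3) for $x$ follows from \eqref{jump} and Step 2. Finally, Lemma~\ref{flop} with $\cG=\cM(w,\xi)$ and $a=a(\xi)$ gives (2) for $(x,s)$.
\end{proof}

For a small irrational $c>0$, set
\[
\cO_w=\cM(w,c\hat\rho),\qquad\omega_w=\cM(w,-c\hat\rho)=\bD\cO_w .
\]
These are the direct images of the structure sheaf and the dualizing sheaf of the normalization of $Z_w$. For $ws>w$, the theorem gives
\begin{equation}\label{three}
Rq_{2*}\cO_w^{\,0}\cong\cO_{ws},\qquad
Rq_{2*}\cO_{ws}^{\,-1}\cong\cO_w,\qquad
Rq_{2*}\omega_w^{\,-1}\cong\omega_{ws}.
\end{equation}
Here the superscripts denote the operation of Section 3.1. For CM sheaves we have $Rq_{1*}\cF^0=\cF$, since $\cT^{-1}(D)$ has degree $-1$ on the fibers. So the first formula shows, by induction, that
\begin{equation}\label{sections}
R\Gamma(\cO_w)=\bO[V].
\end{equation}

\subsection{Lifting morphisms of Bott--Samelson bimodules}
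For a CM sheaf $\cF$ on $\St$, put $\Theta_s\cF=Rq_{2*}\cF^\Xi$. The factorization of the equation $1_D\psi$ of $\Xi$ gives exact sequences
\begin{equation}\label{two sequences}
0\to\cF\to\cF^\Xi\to\cF^0\to0,\qquad
0\to\cF^{-1}\to\cF^\Xi\to\cF\to0,
\end{equation}
in which $\cF$ is placed on $D$. They define natural maps $\cF\to\Theta_s\cF$ and $\Theta_s\cF\to\cF$. For $ws>w$, \eqref{three} gives exact sequences of sheaves
\begin{equation}\label{flags}
\begin{gathered}
0\to\cO_w\to\Theta_s\cO_w\to\cO_{ws}\to0,\qquad
0\to\cO_w\to\Theta_s\cO_{ws}\to\cO_{ws}\to0,\\
0\to\omega_{ws}\to\Theta_s\omega_w\to\omega_w\to0 .
\end{gathered}
\end{equation}
For a word $\uw=(s_1,\dots,s_l)$, not necessarily reduced, define
\[
\cK_\uw=\Theta_{s_l}\cdots\Theta_{s_1}\cO_e,\qquad
\mathsf B_\uw=R\otimes_{R^{s_1}}R\otimes\cdots\otimes_{R^{s_l}}R .
\]
By \eqref{flags} and induction, $\cK_\uw$ is a CM sheaf filtered by sheaves $\cO_y$, where $y$ runs over products of subwords of $\uw$. It is self-dual by \eqref{duality}.

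The group $B$ acts on $V$ and on $\Fl$, and the operations above are canonical. Hence $\cK_\uw$, $\cO_w$, $\omega_w$ and their duality isomorphisms are $B$-equivariant, as are the first and third sequences of \eqref{flags}.

Recall the Rouquier complexes
\[
F_\uw=\bigotimes_i\,[\mathsf B_{s_i}\to R],\qquad F'_\uw=\bigotimes_i\,[R\to\mathsf B_{s_i}],
\]
with each $\mathsf B_{s_i}$ in degree zero. The two maps are multiplication and $1\mapsto\frac12(\alpha_s\otimes1+1\otimes\alpha_s)$. We ignore the internal grading of bimodules.

\begin{pro}\label{lifting}
There are isomorphisms $\Gamma(\cK_\uw)\cong\bO[V]\otimes_R\mathsf B_\uw$, where $R$ acts on the right through $\ev_2$, with the following properties.
\begin{enumerate}
\item For each bimodule map $\varphi:\mathsf B_\uw\to\mathsf B_\uy$, there is a unique map $\cK(\varphi):\cK_\uw\to\cK_\uy$ inducing $1\otimes\varphi$ on global sections. It is $B$-equivariant.
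\item If $\uw$ is a reduced word for $w$, then $\cK(F_\uw)\simeq\omega_w$ and $\cK(F'_\uw)\simeq\cO_w$, equivariantly.
\end{enumerate}
\end{pro}
\begin{proof}
Let $z_y$ be the generic point of $Z_y$. The fiber of $\Xi$ over $z_y$ consists of two reduced $K$-points, one on $D$ and one on $\Sigma$. The map $q_2$ sends them to $z_y$ and $z_{ys}$. Thus $\cK_\uw\otimes K$ is a sum of skyscraper sheaves $K$ at points $z_y$.

Let $\cF=\cK_\uw$, and consider the map
\begin{equation}\label{BS}
\Gamma(\cF)\otimes_{R^s}R\longrightarrow\Gamma(\Theta_s\cF),\qquad
b\otimes f\longmapsto q_1^*b\cdot(f\circ\ev_2\circ q_2).
\end{equation}
The target is torsion free over $\bO[V]$, so identities in it can be checked over $K$. There $\ev_2q_2$ equals $\ev_2q_1$ on $D$ and $s\ev_2q_1$ on $\Sigma$. This shows that \eqref{BS} is well defined. Together with \eqref{linear part}, it also shows that $\frac12(b\alpha_s\otimes1+b\otimes\alpha_s)$ goes to the image of $b$ under $\cF\to\Theta_s\cF$.

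On global sections, the first sequence of \eqref{two sequences} is split by $q_1^*$. Since $R$ has basis $1,\alpha_s$ over $R^s$, the map \eqref{BS} is bijective. It is natural in $\cF$, and it identifies $\Theta_s\cF\to\cF$ with multiplication. Iterating it gives the stated isomorphisms.

(1) The sheaf $\cO_y$ is generated by $1$ at all points of dimension at least $n-1$, and $H^1(\cO_y)=0$ by \eqref{sections}. Hence $\cK_\uw$ is generated by its global sections at all such points.

The stalks of $\cK_\uw$ at the points $z_y$ are the eigenspaces of the right $R$-action on $\Gamma(\cK_\uw)\otimes K$, because $W$ acts faithfully on $\mathfrak a$. Therefore $1\otimes\varphi$ defines a map of sheaves over $K$. It carries global sections to global sections, so it is regular at all points of dimension at least $n-1$. As $\cK_\uy$ is CM, it is regular everywhere. Uniqueness and equivariance can be checked on global sections, where $B$ acts through the factor $\bO[V]$.

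(2) By naturality of \eqref{BS}, the complex $\cK(F_{\uw s})$ is the total complex of $\Theta_s\cK(F_\uw)\to\cK(F_\uw)$. On CM sheaves, $\Theta_s$ is the derived functor $Rq_{2*}(q_1^*(-)\otimes[\cT^{-1}\to\cO])$. By induction, the total complex is therefore quasi-isomorphic to $[\Theta_s\omega_w\to\omega_w]$, and this is $\omega_{ws}$ by \eqref{flags}. The same argument applies to $F'$, using the first sequence of \eqref{flags}.
\end{proof}

\section{Proof of main theorem}
We fix $\Lambda$ and a $\Lambda$-generic pair $(\gamma,\varepsilon)$ over $\kappa$. Sections 4.1 and 4.2 contain the remaining geometry, and Section 4.3 recalls the input from representation theory.

\subsection{Description of $Y_\Lambda$}
The next lemma is known \cite{LLHLM,FLH}. We include a short proof, which linearizes the equations by an orbit map, as is done for attracting loci in \cite[Section 4.1]{BH}.

\begin{lem}\label{cells}
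For $y\in W_f\Lambda$, the variety $Y_\Lambda\cap\Fl_y$ is a representation of $T$ of dimension at most $d$ with no zero weight. A $d$-cycle on $Y_\Lambda$ is determined by its localized class.
\end{lem}
\begin{proof}
Write $\Fl_y=U_y\,y$, where $U_y$ is the unipotent group whose Lie algebra $\mathfrak u_y$ has roots $\Inv(y)$. Let $v_1=\gamma+\varepsilon t\partial_t$, and consider
\[
\mu:U_y\to\mathfrak u_y,\qquad u\mapsto u^{-1}v_1-v_1 .
\]
This map is equivariant for $T$ and loop rotation, which together contract both sides. By genericity, its differential at $1$ is invertible. Hence $\mu$ is an isomorphism, by the graded Nakayama lemma (cf.\ \cite{GG}).

We have $u^{-1}v_0=v_0+t\mu(u)$, and $v_0$ vanishes at $y$. So $uy\in Y_\Lambda$ if and only if $\mu(u)$ involves only those $\beta\in\Inv(y)$ for which $\beta+\delta\notin\Inv(y)$. There is at most one such $\beta$ for each pair $\pm\alpha$ of finite roots. This proves the first claim.

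Given a nonzero $d$-cycle, take $y$ maximal such that the closure of $Y_\Lambda\cap\Fl_y$ occurs in it. The coefficient of $[y]$ in the localized class is the multiplicity of this closure divided by a product of finite roots. It is therefore nonzero.
\end{proof}

Let $\bD_d$ be Grothendieck duality over $\kappa$, shifted by $[-d]$. On complexes supported in $Y_\Lambda$, it maps $D^{\leq0}$ into $D^{\geq0}$, because $\dim Y_\Lambda\leq d$. By biduality we obtain the following criterion.

\begin{cor}\label{criterion}
Let $\cG$ be a bounded coherent complex supported in $Y_\Lambda$. If $\cG$ and $\bD_d\cG$ both lie in $D^{\leq0}$, then $\cG$ is zero or a Cohen--Macaulay sheaf of pure dimension $d$ in degree zero.
\end{cor}

\subsection{Restriction to the affine Springer fiber}
Let $\widetilde V=H\times^BV$. A $B$-equivariant complex $\cF$ on $V\times\Fl$ induces a complex $\widetilde\cF$ on $H\times^B(V\times\Fl)\cong\widetilde V\times\Fl$. All $H$-conjugates of $v_0$ lie in $V$, so there is a morphism
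\[
i:\cB_\kappa\to\widetilde V,\qquad gB\mapsto(g,g^{-1}v_0).
\]
Let $\cO_\cB(-\rho)$ be the square root of the canonical bundle of $\cB$, and define
\[
\Psi(\cF)=R\,\mathrm{pr}_{2*}\bigl(L(i\times\mathrm{id})^*\widetilde\cF\otimes\mathrm{pr}_1^*\cO_\cB(-\rho)\bigr).
\]
This is a bounded coherent complex on $\Fl_\kappa$, since $\widetilde V$ is regular. If $\cF$ is a sheaf, then $\Psi(\cF)\in D^{\leq d}$. If $\cF$ is supported on components $Z_y$ with $y\in W_f\Lambda$, then $\Psi(\cF)$ is supported in $Y_\Lambda$.

We can compute $\Psi$ with a finite flat resolution of $i_*\cO_\cB(-\rho)$ and a \v Cech cover of $\cB$. Truncating the resulting double complex gives the following rule. If $\Psi$ sends every term of a bounded complex of sheaves $\cF^\bullet$ to a sheaf in degree zero, then $\Psi(\cF^\bullet)$ is computed termwise.

\begin{pro}\label{Psi}
The functor $\Psi$ has the following properties.
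\begin{enumerate}
\item $\bD_d\Psi(\cF)\cong\Psi(\bD\cF)$.
\item $\Psi(\cK_\uw)=0$ if the first letter of $\uw$ lies in $S_f$.
\item $\Psi(\omega_w)\in D^{\leq0}$ for $w\in\fW$.
\end{enumerate}
\end{pro}
\begin{proof}
(1) Duality relative to the regular scheme $\widetilde V$ commutes with derived base change along $i$. Now apply Serre duality on $\cB$.

(2) Let $\cF$ be an equivariant CM sheaf on $\St$. The Koszul resolution of $\cF^\Xi$ gives an equivariant triangle on $V\times\Fl$
\[
\pi_s^*R\pi_{s*}\cF\otimes\cT_s^{-1}\longrightarrow\pi_s^*R\pi_{s*}\cF\longrightarrow\Theta_s\cF .
\]
The functor $\Psi$ commutes with $\pi_s^*R\pi_{s*}$ and with tensoring by $\cT_s^{-1}$. So $R\pi_{s*}\Psi(\cF)=0$ implies $\Psi(\Theta_s\cF)=0$. Now $\Psi(\cO_e)$ is the sheaf $\cO_\cB(-\rho)$ on $\cB\subset\Fl$, and $R\pi_{s*}$ kills it for $s\in S_f$. The claim follows by induction on the length of the word.

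(3) Choose reduced words $\uw_0$ and $\uw$ for $w_0$ and $w$. Their concatenation is reduced. The last term of $F_{\uw_0}$ is $R$, in degree $d$, so $F_\uw[-d]$ is a subcomplex of $F_{\uw_0\uw}$. Every word in the quotient begins with a letter of $S_f$. By (2) and Proposition~\ref{lifting}(2),
\[
\Psi(\omega_w)[-d]\cong\Psi(\omega_{w_0w})\in D^{\leq d}.\qedhere
\]
\end{proof}

\subsection{Tilting modules}
Let $\mathcal D$ be the diagrammatic Bott--Samelson category \cite{EW} of the realization $\mathfrak a$ of $(W,S)$ over $\bO$. Its objects are words, and we allow morphisms of all degrees. The Cartan matrix of this realization is a generalized Cartan matrix, and $2$ is invertible. So there is a monoidal functor $\uw\mapsto\mathsf B_\uw$ from $\mathcal D$ to $R$-bimodules \cite{EW,Abe}. It sends the two dot morphisms to the maps used in $F_\uw$ and $F'_\uw$. We may thus regard these as complexes over $\mathcal D$.

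The quotient $\mathcal D/(p,\delta)$ is the diagrammatic category of the realization $\mathfrak t_k$, which is the one used in \cite{RW,BR22}. The action in the next theorem is due to Bezrukavnikov and Riche \cite{BR22}. The description of the morphisms is due to Riche and Williamson \cite[Section 1.3]{RW}.

\begin{thm}[\cite{RW,BR22}]\label{RW}
For $p>h$, the category $\mathcal D/(p,\delta)$ acts on the right on the principal block of $G$, and $s\in S$ acts by the wall-crossing functor. The functor $\uw\mapsto\mathsf T_\uw:=L(e)\cdot\uw$ is full. Its kernel is spanned by the morphisms that factor through a word whose first letter lies in $S_f$.
\end{thm}

The modules $\mathsf T_\uw$ are tilting. If $\uw$ is a reduced word for $w\in\fW$, then $\mathsf T_\uw$ is the sum of $\mathsf T(w)$ and of modules $\mathsf T(y)$ with $y<w$. A proper subword of $\uw$ gives only summands of the latter kind.

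\begin{lem}\label{Rouquier}
If $\uw$ is a reduced word for $w\in\fW$, then $L(e)\cdot F_\uw\simeq\Delta(w)$ and $L(e)\cdot F'_\uw\simeq\nabla(w)$.
\end{lem}
\begin{proof}
All prefixes of $\uw$ represent elements of $\fW$. For $y<ys$ in $\fW$ there is an exact sequence
\[
0\to\Delta(ys)\to\Delta(y)\cdot s\to\Delta(y)\to0,
\]
and $\mathrm{Hom}(\Delta(y)\cdot s,\Delta(y))$ is one-dimensional by adjunction \cite[Chapter II.7]{Ja}. The dot morphism is a nonzero element of this space, because it is the counit of a coalgebra structure on $s$ and $\Delta(y)\cdot s\ne0$. The first claim follows by induction, since wall-crossing is exact. The second is dual.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Step 1.} We construct $\Phi$. Choose a reduced word for each $w\in\Lambda$, and consider the finite set of all their subwords. The morphisms in $\mathcal D$ between two such words form a finitely generated $R$-module. By Theorem~\ref{RW}, those that vanish on $G$-modules are generated by multiples of $p$ and $\delta$, together with finitely many morphisms that factor through words beginning in $S_f$. We take the integer $m$ of Section 2.1 large enough for all these words, and for the words $\uw_0\uw$.

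By Proposition~\ref{lifting}, the assignment $\uy\mapsto\cH^j\Psi(\cK_\uy)$ is a functor on these words. It kills multiples of $p$ and $\delta$, since both vanish on the image of $i$. It kills the other generators by Proposition~\ref{Psi}(2). Passing to direct sums and summands, we get additive functors
\[
\Phi^j:\Tilt(\Rep_\Lambda)\to\Coh(\Fl_\kappa),\qquad \Phi^j(\mathsf T_\uy)=\cH^j\Psi(\cK_\uy).
\]
Applying $\Phi^0$ termwise defines a triangulated functor
\[
\Phi:D^b(\Rep_\Lambda)\cong K^b\Tilt(\Rep_\Lambda)\longrightarrow D^b\Coh(\Fl_\kappa).
\]
Its values are supported in $Y_\Lambda$.

\smallskip
\noindent\textbf{Step 2.} We prove that, for every $w\in\Lambda$,
\begin{equation}\label{claim}
\Phi^j(\mathsf T(w))=0\ \ (j\neq0),\qquad
\Phi(\Delta(w))\cong\Psi(\omega_w),\qquad
\Phi(\nabla(w))\cong\Psi(\cO_w).
\end{equation}

We first draw a consequence. Suppose that \eqref{claim} holds on a lower ideal $\Lambda'\subset\Lambda$, and let $M\in\Rep_{\Lambda'}$. By induction on highest weights, $M$ is an iterated extension of objects $\Delta(y)[j]$ with $y\in\Lambda'$ and $j\geq0$. Likewise it is an iterated extension of objects $\nabla(y)[-j]$. By Proposition~\ref{Psi},
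\[
\Phi(\Delta(y))\cong\Psi(\omega_y)\in D^{\leq0},\qquad
\bD_d\Phi(\nabla(y))\cong\Psi(\omega_y)\in D^{\leq0}.
\]
So $\Phi(M)$ and $\bD_d\Phi(M)$ lie in $D^{\leq0}$. By Corollary~\ref{criterion}, $\Phi(M)$ is zero or a Cohen--Macaulay sheaf of pure dimension $d$.

Now assume \eqref{claim} for all $y<w$ in $\Lambda$, and let $\uw$ be the chosen word for $w$. The terms of $F_\uw$ in positive degrees come from proper subwords. They give a coresolution of the sheaf $\cK_\uw/\omega_w$, by Proposition~\ref{lifting}, and of the module $\mathsf T_\uw/\Delta(w)$, by Lemma~\ref{Rouquier}. By the induction hypothesis, $\Psi$ may be applied termwise to the first coresolution. Hence
\[
\Psi(\cK_\uw/\omega_w)\cong\Phi(\mathsf T_\uw/\Delta(w)),
\]
and this is a sheaf by the previous paragraph.

Since $\Psi(\omega_w)\in D^{\leq0}$, it follows that $\Psi(\cK_\uw)\in D^{\leq0}$. This complex is self-dual, so it is a sheaf by Corollary~\ref{criterion}. This is the first assertion of \eqref{claim}. We may now apply $\Psi$ termwise to the whole of $\cK(F_\uw)$ and $\cK(F'_\uw)$, which gives the other two.

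Thus $\Phi$ sends every module in $\Rep_\Lambda$ to a sheaf of the required kind, or to zero. As $\Phi$ is triangulated, its restriction to $\Rep_\Lambda$ is exact.

\smallskip
\noindent\textbf{Step 3.} We compute the class of the $T$-equivariant sheaf $\Psi(\omega_w)$. The fixed locus $V_\kappa^T$ is an affine space. By homotopy invariance, the derived restrictions of $\omega_w$ to its $\kappa$-points all have the same class in equivariant $K$-theory. Choose a point of $\mathfrak t_\kappa$ where no finite root vanishes. By Lemma~\ref{birational}, the restriction there is the skyscraper sheaf $\kappa_w$ at the fixed point $w$.

For $u\in W_f$, the point $u^{-1}v_0$ lies in $V_\kappa^T$. So the derived fiber of $\widetilde\omega_w$ over $i(uB)$ has class $[\kappa_{uw}]$. Localization on $\cB$ gives
\[
[\Psi(\omega_w)]=\sum_{u\in W_f}\frac{[\cO_\cB(-\rho)|_{u}]}{\prod_\chi(1-e^{-u\chi})}\,[\kappa_{uw}],
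\]
where $\chi$ runs over the tangent weights of $\cB$ at the base point. By equivariant Riemann--Roch \cite{EdG}, the localized class of the support cycle is the leading term of this expression, of degree $-d$. This is \eqref{class}, since $u\mathbf e=(-1)^{\ell(u)}\mathbf e$.

The classes \eqref{class} are linearly independent, so $\Phi(M)\neq0$ whenever $M\neq0$.
\end{proof}

\section{Applications}

\subsection{The cycles of Feng and Le Hung}
Let $\mathbf G$ be as in Section 1.3, and let $G$ be the derived group of its reduction over $k$. Then $H$ is the derived group of the dual group $\check{\mathbf G}$. Let $\widetilde W$ be the extended affine Weyl group. The reduced affine flag variety of $\check{\mathbf G}$ is the disjoint union of the right translates $\Fl\cdot\varpi$, where $\varpi\in\widetilde W$ has length zero.

In this section $Y_\gamma^\varepsilon$ denotes the zero locus of $v_0$ in this larger variety. It is stable under right translation by each $\varpi$. Since $p>h$, the Lie algebra of $\check{\mathbf G}$ is the direct sum of $\mathfrak h$ and its center. The center acts trivially, so our results apply on each component.

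We recall how the cycles $\cZ^{\rm EG}(\sigma)$ are defined. Let $\gamma$ be a regular element of the Cartan subalgebra over $k$. Let $\mathcal C$ be the extended principal block of graded restricted representations of $\Lie\mathbf G_k$, that is, of $G_1T$-modules. Its simple objects have highest weights $x\cdot_p0$ with $x\in\widetilde W$. Its Grothendieck group has a right $\widetilde W$-action, in which $1+s$ acts by wall-crossing and elements of length zero act by translation functors.
\begin{enumerate}
\item[(F1)] (\cite[Part 2]{FLH}; see also \cite[Theorem 1.3.2]{BBMY}.) There is a homomorphism $\mathrm{SS}$ from $K_0(\mathcal C)$ to $d$-cycles on $Y_\gamma^0$ that sends the trivial module to $[\cB]$. It intertwines the twist by $p\lambda$ with left translation by $t^\lambda$. It intertwines the right action with the affine Springer action, which is $[y]\cdot x=[yx]$ on localized classes.
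\item[(F2)] (\cite[Part 1]{FLH}.) Let $\eta$ be the generic point of the $\varepsilon$-line. Specialization from $Y_\gamma^\eta$ to $Y_\gamma^0$ is bijective on $d$-cycles. For a simple object $L$, let $Z^\eta(L)$ be the preimage of $\mathrm{SS}(L)$, and let $Z^1(L)$ be its specialization to $\varepsilon=1$.
\item[(F3)] (\cite[Part 3]{FLH}.) For a suitable $\gamma$ and a simple object $L$ attached to $\sigma$, the cycle $\cZ^{\rm EG}(\sigma)$ is the image of $Z^1(L)$ under the transfer map. This map sends $d$-dimensional irreducible components to irreducible closed substacks of the Emerton--Gee stack.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{effective}]
Specialization and transfer both preserve cycles with nonnegative integer coefficients. It is therefore enough to show that $Z^\eta(L)$ is such a cycle for every simple $L$.

Write the highest weight of $L$ as $w\varpi\cdot_p0+p\lambda$, where $w\varpi\cdot_p0$ is restricted, $w\in\fW$, and $\varpi$ has length zero. Simple modules of restricted highest weight remain simple over the Lie algebra \cite[Chapter II.3]{Ja}. So $[L]$ is the twist by $p\lambda$ of $[L(w)]\cdot\varpi$. Write $[L(w)]=\sum_y c_y[\Delta(y)]$. Since $[\Delta(y)]=[L(e)]\cdot y$, property (F1) gives
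\begin{equation}\label{SS}
\Loc(\mathrm{SS}(L))=\frac1{\mathbf e}\sum_y c_y\sum_{u\in W_f}(-1)^{\ell(u)}[t^\lambda uy\varpi].
\end{equation}

Take $\kappa=k(\varepsilon)$ with $\varepsilon$ transcendental. Since $\gamma$ is regular, the pair $(\gamma+\varepsilon\lambda,\varepsilon)$ is $\Lambda$-generic for every $\Lambda$. Let $\Phi$ be the functor of Theorem~\ref{main} for this pair and an ideal containing $w$. The map $gI\mapsto t^\lambda g\varpi I$ is $T$-equivariant and carries $Y_{\gamma+\varepsilon\lambda}^\varepsilon$ isomorphically onto $Y_\gamma^\varepsilon=Y_\gamma^\eta$. Hence
\[
Z=t^\lambda\cdot\cyc\Phi(L(w))\cdot\varpi
\]
is a $d$-cycle on $Y_\gamma^\eta$ with nonnegative integer coefficients.

By \eqref{class} and the exactness of $\Phi$, the class $\Loc(Z)$ is the right side of \eqref{SS}. Specialization preserves localized classes, because the fixed points are constant in the family. By Lemma~\ref{cells} for $\varepsilon=0$, the specialization of $Z$ is therefore $\mathrm{SS}(L)$. Thus $Z=Z^\eta(L)$ by (F2).
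\end{proof}

\subsection{Supports of potentially crystalline stacks}
Write $\mathrm{JH}(\lambda,\tau)$ for the set of Serre weights $\sigma$ with $n_\sigma(\lambda,\tau)>0$. For a mod $p$ parameter $\bar\rho$, not necessarily tame, let $W_{\rm BM}(\bar\rho)$ be the set of $\sigma$ such that $\bar\rho$ lies in the support of $\cZ^{\rm EG}(\sigma)$.

\begin{cor}\label{supports}
Let $(\lambda,\tau)$ be generic. Then $\bar\rho$ lies in the support of $[\cX_{\mathbb F}^{\lambda+\rho,\tau}]$ if and only if $W_{\rm BM}(\bar\rho)$ meets $\mathrm{JH}(\lambda,\tau)$. In particular, if $(\lambda_i,\tau_i)$ are generic pairs with
\[
\mathrm{JH}(\lambda,\tau)\subset\bigcup_i\mathrm{JH}(\lambda_i,\tau_i),
\]
then this support is contained in $\bigcup_i\cX_{\mathbb F}^{\lambda_i+\rho,\tau_i}$.
\end{cor}
\begin{proof}
By Theorem~\ref{effective}, there is no cancellation on the right side of \eqref{BM}. So the support of the sum is the union of the supports of its terms.
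\end{proof}

\appendix
\section{Proof of Lemma~\ref{flop}}
Let $\cP'$ be the $\mathbb P^1$-bundle over $\Sigma$ of tuples $(v,x_0,x_1,x_2)$ such that $(v,x_0,x_1)\in\Sigma$ and $x_2$ lies on the same fiber of $\pi_s$. Let $D_{ij}=\{x_i=x_j\}$, and let $f:\cP'\to V\times\Fl$ record $(v,x_2)$. Let $\cG'$ be the pullback of $\cG^{-a-1}$ to $\cP'$, twisted by $\cO(aD_{12})$. It is Cohen--Macaulay, and its support is irreducible by Proposition~\ref{divisors}(2).

Locally, the restriction of $v$ to the fiber of $\pi_s$ is a binary quadratic form. On $\Sigma$ this form is $c\,\ell_0\ell_1$, where $\ell_i$ is a linear form defining $x_i$ and $c$ is a function. So the section $\psi$ attached to the pair $(x_1,x_2)$ factors as
\[
\psi_{12}=c\cdot1_{D_{02}} .
\]
Both factors are nonzerodivisors on $\cG'$. By flat base change and the projection formula,
\[
Rq_{2*}\cF^a\cong Rf_*(\cG'/\psi_{12}).
\]
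The factorization gives an exact sequence
\[
0\to\cG'(-D_{02})/c\to\cG'/\psi_{12}\to\cG'|_{D_{02}}\to0 .
\]

The scheme $\{c=0\}$ is the locus where $v$ vanishes on the whole fiber. On it, the point $x_1$ is unconstrained. The first term is the pullback of a sheaf in the variables $(v,x_0)$, twisted by
\[
\cO\bigl((-a-1)D_{01}+aD_{12}-D_{02}\bigr).
\]
This line bundle has degree $-1$ in $x_1$. Since $f$ forgets $x_1$, the functor $Rf_*$ kills the first term.

Under $D_{02}\cong\Sigma$, the last term is $q_1^*\cG(-D)|_\Sigma$, and $f$ becomes $q_1$. This sheaf is resolved by $q_1^*\cG\otimes[\cT^{-1}\to\cO(-D)]$. We have $Rq_{1*}\cO(-D)=0$ and $Rq_{1*}\cT^{-1}=\cO[-1]$, so its direct image is $\cG$. \qed

\end{document}
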